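\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\begin{document}

\title{Bareket's conjecture for convex domains:
every coupling in the plane and strong coupling in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the disk is the unique maximiser of the first Robin eigenvalue
among convex planar domains of given area,
for every negative value of the boundary parameter.
In higher dimensions, we prove the corresponding statement for the ball
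whenever the parameter lies below a threshold
determined by the volume and the dimension.
The planar proof uses trial functions whose sublevel sets are Wulff shapes.
Their energy is bounded by an explicit functional of the support function,
which we estimate by Fourier series.
\end{abstract}

%---------------------%
\section{Introduction}
%---------------------%

Among membranes of equal area with a fixed edge,
the round one has the deepest tone.
This theorem of Faber and Krahn survives if the edge is only elastically supported.
In quantum terms, a repulsive wall costs the least energy when it is spherical.
For an attractive wall, one expects instead
that the sphere binds a particle most weakly.

Both situations are described by the eigenvalue problem
\begin{equation}\label{problem}
\left\{
\begin{aligned}
  -\Delta u &=\lambda u && \mbox{in} \quad \Omega \,, \\
  \frac{\partial u}{\partial \nu} + \alpha \;\! u &=0
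  && \mbox{on} \quad \partial\Omega \,,
\end{aligned}
\right.
\end{equation}
where $\Omega\subset\Real^d$ is a bounded Lipschitz domain
with outward unit normal~$\nu$ and $\alpha\in\Real$.
We write $\lambda_1^\alpha(\Omega)$ for the lowest eigenvalue
and $B_R$ for the ball of the same volume as~$\Omega$.
For $\alpha>0$, the ball is the minimiser,
as shown by Bossel~\cite{Bossel} and Daners~\cite{Daners}.

For $\alpha<0$, Bareket~\cite{Bareket} conjectured in 1977 that
$\lambda_1^\alpha(\Omega)\leq\lambda_1^\alpha(B_R)$ in the plane.
Ferone, Nitsch and Trombetti~\cite{FNT} confirmed the inequality in all dimensions
in a neighbourhood of the ball whose size depends on~$\alpha$.
Freitas and Krej\v{c}i\v{r}\'{\i}k~\cite{FK} proved it in the plane
for small~$|\alpha|$, and showed that spherical shells violate it for large~$|\alpha|$.
Recently, Dai, Sun and Zhang~\cite{DSZ} gave a computer-assisted proof
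that it holds for all planar Lipschitz domains
precisely when $|\alpha|R\leq\beta_c\approx 4.11$.
If the perimeter is fixed instead of the volume,
the ball is the maximiser for every $\alpha<0$, see \cite{AFK,BFNT,Zhao}.

Under the volume constraint, convexity is expected to remove
every restriction on~$\alpha$; this problem is recorded as open in~\cite{BFNT}.
Gavitone, Krej\v{c}i\v{r}\'{\i}k and Paoli~\cite{GKP} solved it in all dimensions
for $\alpha\in[\alpha_0,0]$, where~$\alpha_0$ depends on the volume and the dimension.
At the other end, Pankrashkin and Popoff~\cite{PP} obtained the inequality
for each smooth star-shaped domain,
once $\alpha$ is below a threshold which depends on the domain.

Our main result solves the convex problem completely in the plane.

\begin{Theorem}\label{Thm.plane}
Let $\Omega\subset\Real^2$ be a bounded convex domain
and let $B_R$ be the disk of the same area. Then
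\[
  \forall\alpha<0\,,\qquad \lambda_1^\alpha(\Omega)\leq\lambda_1^\alpha(B_R)\,,
\]
with equality only if $\Omega$ is a disk.
\end{Theorem}

In higher dimensions, we settle the regime of strong coupling
uniformly in the domain.

\begin{Theorem}\label{Thm.strong}
For every $d\geq3$ there is $\Lambda_d>0$ with the following property.
If $\Omega\subset\Real^d$ is a bounded convex domain and $|B_R|=|\Omega|$, then
\[
  \forall\alpha\leq-\Lambda_d/R\,,\qquad
  \lambda_1^\alpha(\Omega)\leq\lambda_1^\alpha(B_R)\,,
\]
with equality only if $\Omega$ is a ball.
\end{Theorem}

Together with~\cite{GKP}, Theorem~\ref{Thm.strong} leaves at most
a compact interval of negative values of~$\alpha R$ undecided in each dimension $d\geq3$.
We do not close this gap, and our constant~$\Lambda_d$ is not explicit.
Nor do we treat non-convex simply connected planar domains,
for which the range $|\alpha|R>\beta_c$ remains open.

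The small-coupling results of \cite{FK,GKP} rest on the parallel coordinates
of Payne and Weinberger~\cite{PW}, that is,
on trial functions of the distance to the boundary.
In the plane, this comparison stops at $|\alpha|R\approx1.67$
(see \cite[Sec.~2.1]{DSZ}).
To go further, we let the trial function vary along the boundary.

Let $k>0$ be given by $\lambda_1^\alpha(B_R)=-k^2$ and put
\[
  Q[f]:=\int_\Omega\big(|\nabla f|^2+k^2f^2\big)+\alpha\int_{\partial\Omega}f^2\,.
\]
Then $\lambda_1^\alpha(\Omega)<\lambda_1^\alpha(B_R)$
if, and only if, $Q[f]<0$ for some $f\in W^{1,2}(\Omega)$.
In the plane we always dilate so that $k=1$.
With the modified Bessel function $\phi:=I_0$ and $q:=\phi'/\phi$,
we then have $\sigma:=-\alpha=q(R)$. We set
\begin{equation}\label{constants}
\begin{gathered}
  A:=\phi(R)^2q'(R)\,,\qquad
  X:=\phi(R)^2-\phi'(R)^2-1\,,\qquad
  \kappa:=\frac{2\sigma RA}{X+1}\,,\\
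  M(s):=\int_0^s\big(\phi'(r)^2+\phi(r)^2-1\big)(s-r)\,\der r\,.
\end{gathered}
\end{equation}
Let $h(\theta):=\sup_{x\in\Omega}x\cdot e_\theta$,
with $e_\theta:=(\cos\theta,\sin\theta)$, be the support function of~$\Omega$.
The mean value of a function~$v$ on the circle is denoted by $\av{v}$ or~$\bar v$.
The key estimate is the following.

\begin{Lemma}\label{Lem.key}
Let $\Omega\subset\Real^2$ be a bounded convex domain and $k=1$.
Given a Lipschitz function~$\varphi$ on the circle with $0\leq\varphi<h$, put
\[
  u:=\frac{e^{2\sigma\varphi}-1}{2\sigma}\,,\qquad
  g:=(X+1)u-\varphi\,,\qquad
  \delta:=(\bar\varphi+R-\bar h)_+\,.
\]
Then there is a Lipschitz function~$f$ on~$\Omega$ such that
\begin{equation}\label{key}
  \frac{Q[f]}{2\pi}\leq R(A-1)(\bar h-R)
  +\av{(h-R)g-h'g'+\frac{g'^2}{2X}}
  +\frac{(X+1)(\kappa-1)}{2\sigma}\av{u-\varphi}
  +\frac{\av{\varphi^2}}{2}+M(\delta)\,.
\end{equation}
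\end{Lemma}

The function~$f$ depends only on
$\max_\theta\big(x\cdot e_\theta-h(\theta)+\varphi(\theta)\big)$.
For $\varphi=0$ this gives parallel coordinates,
and if $h-\varphi$ is constant it gives radial functions, as used in~\cite{FNT}.
We shall make~$g$ affine in~$h$. This choice is suggested by Minkowski's formula,
which is also the source of the curvature bound in~\cite{PP}.
The proof of Theorem~\ref{Thm.plane} does not use the results of~\cite{DSZ}.
Its only numerical input is the value of $I_0$ and~$I_1$ at seven points.

Section~\ref{Sec.pre} collects the tools from convex geometry,
the properties of the radial solutions,
and two estimates in parallel coordinates.
Lemma~\ref{Lem.key} and the two theorems are proved in Section~\ref{Sec.proofs}.

%---------------------%
\section{Preliminaries}\label{Sec.pre}
%---------------------%

\subsection{Elements of convex analysis}
Our reference for convex bodies is~\cite{Schneider}.
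We write $|K|$ for the volume of~$K$, $|\partial K|$ for its perimeter, and $n:=d-1$.
Let $\rho$ be the distance to~$\partial\Omega$,
let $r_\Omega:=\sup_\Omega\rho\leq R$ be the inradius,
and let $\Omega_t:=\{x\in\Omega:\rho(x)>t\}$.
The function $K\mapsto|\partial K|^{1/n}$ is monotone,
and superadditive under Minkowski addition. Therefore
\begin{equation}\label{BM}
  |\partial\Omega_t|^{1/n}\leq
  \big(|\partial\Omega_s|^{1/n}-(t-s)|\partial B_1|^{1/n}\big)_+
  \qquad\mbox{for}\quad 0\leq s\leq t\,.
\end{equation}

Now let $d=2$. Then $|\partial\Omega|=2\pi\bar h$ and $|\Omega|=\pi\av{h^2-h'^2}$,
and the distribution $h+h''$ is the surface area measure of~$\Omega$.
Place the origin at the Steiner point, which lies in~$\Omega$.
Then $m:=\min h>0$, and the Fourier coefficients~$h_j$ vanish for $j=\pm1$. Hence
\[
  D:=\bar h^2-R^2=\sum_{|j|\geq2}(j^2-1)|h_j|^2\,,
\]
and $\bar h>R$ unless $\Omega$ is a disk.
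Since $\sum_{|j|\geq2}(j^2-1)^{-1}=3/2$, the Cauchy--Schwarz inequality gives
$(\bar h-m)^2\leq\frac32D$. Also $\av{(h-\bar h)^2}\leq\frac13D$.
With $p:=h-m$, we thus have
\begin{equation}\label{Fourier}
  \av{h'^2}\leq\tfrac43D\,,\qquad
  \bar p^2\leq\tfrac32D\,,\qquad
  \av{p^2}\leq\tfrac{11}{6}D\,.
\end{equation}

The \emph{Wulff shape} of a Lipschitz function~$\psi$ on the circle is
$W_\psi:=\{x\in\Real^2: x\cdot e_\theta\leq\psi(\theta)\ \mbox{for all}\ \theta\}$.
The function~$\psi$ need not be a support function.

\begin{Lemma}\label{Lem.Wulff}
One has $|\partial W_\psi|\leq2\pi(\bar\psi)_+$.
If $\psi>0$, then also $|W_\psi|\geq\pi\av{\psi^2-\psi'^2}$.
\end{Lemma}
\begin{proof}
We may assume that $W_\psi$ is non-empty.
Its support function~$H$ satisfies $v:=\psi-H\geq0$, which gives the first claim.
Let $\psi>0$. By Aleksandrov's lemma \cite[Sec.~7.5]{Schneider},
the surface area measure $H+H''$ is concentrated on $\{v=0\}$.
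Hence $\av{Hv-H'v'}=0$, and
\[
  \pi\av{\psi^2-\psi'^2}=|W_\psi|+\pi\av{v^2-v'^2}.
\]
The surface area measure of a convex body gives positive mass
to every open half-circle.
So the components of $\{v>0\}$ are arcs of length at most~$\pi$,
and Wirtinger's inequality on each of them yields $\av{v^2-v'^2}\leq0$.
\end{proof}

\subsection{Balls}
Let $d=2$ and $k=1$, and regard the quantities in~\eqref{constants}
as functions of the radius. The equation $\phi''+\phi'/r=\phi$ gives
\begin{equation}\label{radial}
  q'=1-q^2-\frac qr\,,\qquad
  (r\phi\phi')'=r(\phi'^2+\phi^2)\,,\qquad
  \big(r(X+1)\big)'=\phi'^2+\phi^2\,,\qquad
  (rA)'=\frac{\phi\phi'}{r}\,,
\end{equation}
as well as $X'=2\phi'^2/r$.
The Taylor series of~$\phi$ has non-negative coefficients.
It follows that $X$, $A$ and $M(s)/s^2$ are positive and increasing.
In particular, $q$ is increasing and $0<q<1$.
Put $T:=\artanh q$ and $S:=(\sinh^2T-T^2)/T$, both increasing in~$R$.
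The series of $I_0$ and~$I_1$ give the following values, rounded to four decimals:
\begin{equation}\label{values}
\begin{array}{c|cccccc}
 R & 2.2 & 3 & 3.5 & 4 & 4.5 & 5\\ \hline
 q & 0.7280 & 0.8100 & 0.8411 & 0.8635 & 0.8803 & 0.8934\\
 T & 0.9245 & 1.1270 & 1.2249 & 1.3070 & 1.3772 & 1.4384\\
 S & 0.2953 & 0.5657 & 0.7493 & 0.9362 & 1.1235 &
\end{array}
\end{equation}
They also give $A(2.2)\approx0.961$, $A(3)\approx1.761$ and $M(1.5)\approx0.383$.

\begin{Proposition}\label{Prop.radial}
The following properties hold.
\begin{itemize}
\item[\emph{(i)}] $\kappa<1.065$ for every $R>0$.
\item[\emph{(ii)}] $T<R$, and $R/T$ is increasing for $R\geq2.2$.
\item[\emph{(iii)}] $M(s)\leq0.18\,s^2$ for $0\leq s\leq1.5$.
\end{itemize}
\end{Proposition}
\begin{proof}
Put $z:=r(1-q^2)=q+rq'$.
From $\kappa=2rqq'/(1-q^2)=2rq-2q^2/(1-q^2)$ and~\eqref{radial} we get
\[
  z'=(1-q^2)(1-\kappa)\,,\qquad
  \kappa'=\frac{2(z^2-\kappa)}{z}\,,\qquad
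  \kappa\,(1-q^2)=2q(z-q)\,.
\]
At a critical point of~$\kappa$ we have $\kappa=z^2$,
and the last identity becomes $z^2q^2=(z-q)^2+q^2$.
So $\kappa>1$ and $\kappa''=4z'<0$ there.
Thus $\kappa$ has at most one critical point, which is a maximum.
Now $\kappa(3)\approx1.0447$ and $z(3)^2\approx1.0646$, so $\kappa'(3)>0$.
Therefore $\kappa$ increases on an interval $(0,r_*)$ with $3<r_*\leq\infty$,
and decreases afterwards.
On $[3,r_*)$ we have $\kappa>1$, hence $z$ decreases and $\kappa<z^2\leq z(3)^2$.
This proves~(i).

Next, $T'=q'/(1-q^2)<1$, so $T<R$.
For $R\geq2.2$ we have $RT'=\kappa/(2q)<0.74<T$, which proves~(ii).
Finally, (iii) follows from the monotonicity of $M(s)/s^2$.
\end{proof}

For $d\geq3$ we normalise differently, by taking $R=1$.
Then $\phi$ denotes the positive radial eigenfunction of~$B_1$,
a multiple of $r^{1-d/2}I_{d/2-1}(kr)$.
The function $b:=\phi\phi'$ is increasing, and
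\begin{equation}\label{radial.d}
  b'+\frac nr\,b=\phi'^2+k^2\phi^2\,,\qquad b(1)=-\alpha\,\phi(1)^2\,.
\end{equation}
The constant trial function shows that $k\to\infty$ as $\alpha\to-\infty$.
We have $\phi'\leq k\phi$, and the large-argument asymptotics
of the Bessel functions give
\begin{equation}\label{asymptotics}
  \frac{\phi'(r)}{k\,\phi(r)}\longrightarrow1
  \qquad\mbox{as $k\to\infty$, uniformly for $r\in[\tfrac12,1]$.}
\end{equation}

\subsection{Parallel coordinates}
The first estimate disposes of planar domains of large perimeter.

\begin{Lemma}\label{Lem.long}
Let $d=2$, $k=1$ and $y:=\bar h/R-1$.
Then $\lambda_1^\alpha(\Omega)<\lambda_1^\alpha(B_R)$, unless
\begin{equation}\label{short}
  y\leq\frac{R}{2T}-1-\frac{S}{2R}\,.
\end{equation}
\end{Lemma}
\begin{proof}
Take $f:=\cosh\big((T-\rho)_+\big)$.
By the coarea formula, \eqref{BM} and $T<R\leq\bar h$,
\[
  Q[f]\leq|\Omega|+2\pi\int_0^T(\cosh2r-1)(\bar h-T+r)\,\der r
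  -2\pi\sigma\bar h\cosh^2T\,.
\]
Since $\sigma=\tanh T$, the right-hand side equals $\pi(R^2-2\bar hT-ST)$.
\end{proof}

The second estimate is used for $d\geq3$ and $R=1$.
We extend the normal by $\nu:=-\nabla\rho$
and write $\dive_\top Z:=\dive Z-\nu\cdot DZ\,\nu$
for the tangential divergence along the surfaces $\partial\Omega_t$.

\begin{Lemma}\label{Lem.weight}
Let $0<s<r_\Omega$ and let $\omega>0$ be Lipschitz on~$\overline\Omega$.
Let $Z$ be a Lipschitz vector field with $|Z|\leq\omega$
on $U:=\Omega\setminus\overline{\Omega_s}$.
Then $f:=\phi(1-\rho)\sqrt\omega$ satisfies
\[
  Q[f]\leq\int_0^sb(1-t)\,J(t)\,\der t+E\,,
\]
where
\begin{align*}
  J(t)&:=\int_{\partial\Omega_t}
  \left(\frac{\phi(1-t)}{\phi'(1-t)}\,\frac{|\nabla\omega|^2}{4\omega}
  +\frac{n\,\omega}{1-t}-\dive_\top Z\right),\\
  E&:=\int_{\Omega_s}\big(|\nabla f|^2+k^2f^2\big)
  -b(1-s)\int_{\partial\Omega_s}\omega\,.
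\end{align*}
\end{Lemma}
\begin{proof}
Put $r:=1-\rho$, $G:=b(r)\omega$ and $Y:=b(r)Z$. By~\eqref{radial.d},
\[
  |\nabla f|^2+k^2f^2=\phi(r)^2\,\frac{|\nabla\omega|^2}{4\omega}
  +\frac nr\,G+\nu\cdot\nabla G \quad\mbox{in } U\,,
  \qquad G=-\alpha f^2\quad\mbox{on }\partial\Omega\,.
\]
Moreover $\dive_\top Y=b(r)\dive_\top Z$.
By the coarea formula, it is enough to show that
\begin{equation}\label{parts}
  \int_U\dive_\top Y\leq
  \int_{\partial\Omega}G-\int_{\partial\Omega_s}G-\int_U\nu\cdot\nabla G\,.
\end{equation}
Let $w$ be a mollification of the signed distance to~$\partial\Omega$,
taken negative in~$\Omega$, and let $v:=\nabla w$.
Then $w$ is convex and $|v|\leq1$. We have
\[
  |v|^2\dive Y-v\cdot DY\,v
  =\dive\big(|v|^2Y-(Y\cdot v)v\big)+Y\cdot(\Delta w\,I-D^2w)\,v\,.
\]
Since $0\leq\Delta w\,I-D^2w\leq\Delta w\,I$,
the last term is at most $G\Delta w=\dive(Gv)-v\cdot\nabla G$.
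Integrate over~$U$ and remove the mollification.
Then $v\to\nu$ almost everywhere in~$U$
and at all regular points of $\partial\Omega$ and $\partial\Omega_s$.
The flux of $|v|^2Y-(Y\cdot v)v$ therefore tends to zero, and \eqref{parts} follows.
\end{proof}

%---------------%
\section{Proofs}\label{Sec.proofs}
%---------------%

\subsection{Proof of Lemma~\ref{Lem.key}}
We take $f:=\Phi(\zeta)$, where
\[
  \zeta(x):=\max_\theta\big(x\cdot e_\theta-h(\theta)+\varphi(\theta)\big)\,,
  \qquad
  \Phi(t):=
  \begin{cases}
    \phi(R+t) & \mbox{if}\quad -R\leq t\leq0\,,\\
    \phi(R)\,e^{\sigma t} & \mbox{if}\quad t\geq0\,.
  \end{cases}
\]
The function~$\zeta$ is convex and $|\nabla\zeta|=1$ almost everywhere.
As $\varphi\geq0$, we have $\zeta\geq-\rho\geq-R$ in~$\Omega$
and $\zeta\geq0$ on~$\partial\Omega$.
Let $K_t:=\{x\in\overline\Omega:\zeta(x)\leq t\}$.
This is the Wulff shape of $h-\eta_t$, where $\eta_t:=(\varphi-t)_+$.
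We split $Q[f]=|\Omega|+Q_1+Q_2$, with
\[
  Q_1:=\int_{K_0}\big(|\nabla f|^2+f^2-1\big)\,,\qquad
  Q_2:=\int_{\Omega\setminus K_0}\big(|\nabla f|^2+f^2-1\big)
  -\sigma\int_{\partial\Omega}f^2\,.
\]

For $0<r<R$, Lemma~\ref{Lem.Wulff} gives
$|\partial K_{r-R}|\leq2\pi(r+\bar h-R-\bar\varphi)_+$.
Note that $\delta<R$, because $\varphi<h$.
By the coarea formula and~\eqref{radial},
\begin{equation}\label{inner}
  \frac{Q_1}{2\pi}
  \leq\int_0^R(\phi'^2+\phi^2-1)(r+\bar h-R-\bar\varphi)_+\,\der r
  =\sigma R\,\phi(R)^2-\frac{R^2}{2}+RX(\bar h-R-\bar\varphi)+M(\delta)\,.
\end{equation}

To estimate~$Q_2$, put $G(t):=(X+1)e^{2\sigma t}-1$.
Since $X+1=(1-\sigma^2)\phi(R)^2$, we have
\[
  |\nabla f|^2+f^2-1=G(\zeta)+\sigma(\Phi^2)'(\zeta)
  \qquad\mbox{in}\quad\Omega\setminus K_0\,.
\]
For $t>0$, the boundary of~$K_t$ consists of
$\Omega\cap\{\zeta=t\}$ and $\partial\Omega\cap\{\zeta\leq t\}$.
We apply the coarea formula to the term $\sigma(\Phi^2)'(\zeta)$
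and the layer-cake formula to the other two terms of~$Q_2$. This gives
\begin{equation}\label{layer}
\begin{aligned}
  Q_2={}&X\big(|\Omega|-|K_0|\big)
  +\int_0^\infty G'(t)\big(|\Omega|-|K_t|\big)\,\der t\\
  &-\sigma\phi(R)^2|\partial\Omega|
  -\sigma\int_0^\infty(\Phi^2)'(t)\big(|\partial\Omega|-|\partial K_t|\big)\,\der t\,.
\end{aligned}
\end{equation}
The coefficients $X$, $G'$ and $(\Phi^2)'$ are positive.
For $t\geq0$ we have $h-\eta_t>0$, so Lemma~\ref{Lem.Wulff} yields
\[
  |\partial\Omega|-|\partial K_t|\geq2\pi\av{\eta_t}\,,\qquad
  |\Omega|-|K_t|\leq
  2\pi\av{h\eta_t-h'\eta_t'-\tfrac12\eta_t^2+\tfrac12\eta_t'^2}.
\]
We insert these bounds in~\eqref{layer} and integrate in~$t$ for fixed~$\theta$.
Since $G(0)=X$,
\begin{align*}
  X\eta_0+\int_0^\infty G'\eta_t\,\der t&=\int_0^\varphi G\,\der t=g\,,
  &
  X\eta_0^2+\int_0^\infty G'\eta_t^2\,\der t
  &=\frac{X+1}{\sigma}(u-\varphi)-\varphi^2\,,\\
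  X\eta_0'+\int_0^\infty G'\eta_t'\,\der t&=G(\varphi)\varphi'=g'\,,
  &
  X\eta_0'^2+\int_0^\infty G'\eta_t'^2\,\der t
  &=\frac{g'^2}{G(\varphi)}\leq\frac{g'^2}{X}\,.
\end{align*}
In addition, $\int_0^\infty(\Phi^2)'\eta_t\,\der t=\phi(R)^2(u-\varphi)$. Hence
\begin{equation}\label{outer}
  \frac{Q_2}{2\pi}\leq-\sigma\phi(R)^2\,\bar h
  +\av{hg-h'g'+\frac{g'^2}{2X}+\frac{\varphi^2}{2}}
  -\left(\frac{X+1}{2\sigma}+\sigma\phi(R)^2\right)\av{u-\varphi}.
\end{equation}
It remains to add $|\Omega|/(2\pi)=R^2/2$, \eqref{inner} and~\eqref{outer}.
The identities
\[
  g-X\varphi=(X+1)(u-\varphi)\,,\qquad
  R(X+1)-\sigma\phi(R)^2=RA=\frac{(X+1)\kappa}{2\sigma}
\]
turn the sum into~\eqref{key}.
\qed

\subsection{Proof of Theorem~\ref{Thm.plane}}
Let $\Omega$ be different from a disk, so that $\bar h>R$.
We take $k=1$ and place the origin at the Steiner point.
Our task is to find~$f$ with $Q[f]<0$.

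\medskip\noindent
\fbox{Case $A<1$.}
Lemma~\ref{Lem.key} with $\varphi=0$ gives $Q[f]\leq2\pi R(A-1)(\bar h-R)<0$.
(This is, up to its endpoint, the range found in \cite[Thm.~2.1]{DSZ}
by comparison with annuli.)

\medskip\noindent
\fbox{Case $A\geq1$.}
Now $R>2.2$, so $\sigma>0.728$ and $\sigma R>1.6$.
Proposition~\ref{Prop.radial}(i) gives $(X+1)/A=2\sigma R/\kappa>3$. Consequently,
\begin{equation}\label{tau}
  \tau:=\frac{2(A-1)}{X}
  =\frac{2A}{X+1}\left(1-\frac{(X+1)/A-1}{X}\right)
  \leq\frac{\kappa}{\sigma R}\left(1-\frac2X\right).
\end{equation}
In particular, $0\leq\tau R<1.5$.

Let $0<\varepsilon\leq1.5/R$, so that $\varepsilon<1$.
We define~$\varphi$ by requiring that
\[
  g=X\varepsilon p\,,\qquad p=h-m\,.
\]
As a function of $\varphi\geq0$, the quantity~$g$ vanishes at zero
and has derivative at least~$X$.
So $\varphi$ is well defined, non-negative and Lipschitz.
From $g=Xu+(u-\varphi)$ we obtain
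\[
  0\leq\varphi\leq u\leq\varepsilon p<h\,.
\]
Thus Lemma~\ref{Lem.key} applies, and we estimate the terms of~\eqref{key}.

Since $\av{h^2-h'^2}=R^2$, we have
\[
  \av{(h-R)g-h'g'}=-X\varepsilon\,(R+m)(\bar h-R)\,.
\]
The inequality $x-\log(1+x)\leq x^2/2$, for $x\geq0$, gives
$0\leq u-\varphi\leq\sigma u^2\leq\sigma\varepsilon^2p^2$.
Next, $\delta\leq\varepsilon\bar p$,
and also $\delta\leq(\varepsilon\bar h+R-\bar h)_+\leq\varepsilon R\leq1.5$.
So $M(\delta)\leq0.18\,\varepsilon^2\bar p^2$ by Proposition~\ref{Prop.radial}(iii).
By~\eqref{Fourier} and $\kappa<1.065$,
the terms quadratic in~$\varepsilon$ add up to at most
\[
  \frac{\varepsilon^2D}{2}
  \left(\frac43X+\frac{11}{6}\big(0.065\,(X+1)+1\big)+0.54\right)
  \leq\frac{\varepsilon^2DX\Theta}{2}\,,
  \qquad \Theta:=1.453+\frac{2.5}{X}\,.
\]
Recalling that $D=(\bar h-R)(\bar h+R)$, we arrive at
\[
  \frac{Q[f]}{2\pi X(\bar h-R)}\leq
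  \frac{\tau R}{2}-\varepsilon(R+m)+\frac{\varepsilon^2}{2}\,\Theta\,(\bar h+R)\,.
\]
If $\tau=0$, this is negative for small~$\varepsilon$.
Otherwise we choose $\varepsilon:=\tau R/(R+m)$, which is admissible.
Then $Q[f]<0$ provided that
\begin{equation}\label{goal}
  \tau\Theta<\frac{(R+m)^2}{R(\bar h+R)}\,.
\end{equation}

By~\eqref{tau}, the left-hand side satisfies
\begin{equation}\label{left}
  \tau\Theta\leq\frac{1.453\,\kappa}{\sigma R}<\frac{1.55}{\sigma R}\,.
\end{equation}
For $R\leq3$ we use instead $A<1.77$, $X\geq3A-1$ and $24(A-1)\leq(3A-1)^2$:
\begin{equation}\label{left.small}
  \tau\Theta\leq\frac{2.906\,(A-1)}{3A-1}+\frac{5(A-1)}{(3A-1)^2}
  \leq0.52+\frac{5}{24}<0.73\,.
\end{equation}

As for the right-hand side of~\eqref{goal},
we may assume~\eqref{short}, by Lemma~\ref{Lem.long}.
Write $\bar h=R(1+y)$.
We have $m>0$, and $m\geq\bar h-\sqrt{3D/2}$ by~\eqref{Fourier}. Hence
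\begin{equation}\label{right}
  \frac{(R+m)^2}{R(\bar h+R)}\geq\max\left\{\frac{1}{2+y}\,,\,F(y)\right\},
  \qquad
  F(y):=\Big(\sqrt{2+y}-\sqrt{3y/2}\,\Big)_+^2\,.
\end{equation}
The function~$F$ is non-increasing.

If $R\geq5$, then \eqref{short} gives $2+y\leq1+R/(2T)$.
By the monotonicity of $T$ and~$q$, and by~\eqref{values},
\[
  \frac{1.55\,(2+y)}{R}\leq1.55\left(\frac15+\frac{1}{2T(5)}\right)<0.85<\sigma\,.
\]
Together with \eqref{left} and~\eqref{right}, this proves~\eqref{goal}.

If $R$ lies in an interval $[R_-,R_+]\subset[2.2,5]$,
then \eqref{short} and Proposition~\ref{Prop.radial}(ii) give
\[
  y\leq\frac{R_+}{2T(R_+)}-1-\frac{S(R_-)}{2R_+}\,.
\]
We bound $\tau\Theta$ by~\eqref{left.small} on the first interval below,
and by $1.55/(R_-\,q(R_-))$ on the others. The values~\eqref{values} yield
\[
\begin{array}{c|ccccc}
 [R_-,R_+] & [2.2,3] & [3,3.5] & [3.5,4] & [4,4.5] & [4.5,5]\\ \hline
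 y\leq & 0.282 & 0.348 & 0.437 & 0.530 & 0.626\\
 F(y)\geq & 0.739 & 0.655 & 0.564 & 0.488 & 0.424\\
 \tau\Theta\leq & 0.730 & 0.638 & 0.527 & 0.449 & 0.392
\end{array}
\]
So \eqref{goal} holds for every $R>2.2$, and Theorem~\ref{Thm.plane} is proved.
\qed

\subsection{Proof of Theorem~\ref{Thm.strong}}
We take $R=1$ and argue by contradiction.
Suppose that there are a sequence $k\to\infty$
and corresponding convex domains~$\Omega$ of volume~$|B_1|$,
none of them a ball, for which $Q\geq0$.
We omit the index of the sequence.
After passing to a subsequence, one of the following three cases occurs.

\medskip\noindent
\fbox{Thin domains.}
Let $\gamma:=6n$ and suppose that $\Omega\subset\{|x_1|<1/\gamma\}$
after a rigid motion. Take
\[
  \omega:=\cosh\gamma x_2\,,\qquad
  Z:=2^{-1/2}\,(\gamma x_1\omega,\ \sinh\gamma x_2,\ 0,\dots,0)\,.
\]
Then $|Z|\leq\omega$ and $|\nabla\omega|\leq\gamma\omega$, and
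\[
  \sqrt2\,\dive_\top Z
  =\gamma\omega\,(2-\nu_1^2-\nu_2^2)-\gamma^2x_1\nu_1\nu_2\sinh\gamma x_2
  \geq\tfrac12\gamma\omega\,.
\]
Thus $\dive_\top Z>2.1\,n\omega$.
Since $r_\Omega\leq\frac12$, it follows from~\eqref{asymptotics}
that $J<0$ on $(0,r_\Omega)$ for large~$k$.
Letting $s\to r_\Omega$ in Lemma~\ref{Lem.weight}, we get $Q[f]<0$, a contradiction.

In the remaining cases the minimal widths are bounded below.
As the volume is fixed, the diameters are bounded above.
By Blaschke's selection theorem, we may assume that translates of~$\Omega$
converge to a convex body~$K$ with $|K|=|B_1|$ and $0\in\operatorname{int}K$.

\medskip\noindent
\fbox{The limit is not a ball.}
Let $L\subset\operatorname{int}K$ be a smooth convex body
and let $\pi_L$ be the nearest-point projection onto~$L$.
We apply Lemma~\ref{Lem.weight} with
$Z:=x-\pi_L(x)$ and $\omega:=\max\{\dist(x,L),s\}$.
Here $s$ is fixed, and so small that $\dist(x,L)>s$ on~$U$ for large~$k$.
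By~\eqref{asymptotics}, we have $E\leq o(\phi(1)^2)$,
and the measures $2\phi(1)^{-2}\,b(1-t)\,\der t$ on $[0,s]$
converge weakly to the unit mass at $t=0$.
Integrals of continuous functions of $(x,\nu)$ over the boundary
are continuous under Hausdorff convergence of convex bodies.
Therefore $Q\geq0$ gives in the limit
\[
  \int_{\partial K}\dive_\top Z\leq n\int_{\partial K}\dist(x,L)\,.
\]
Let $P$ be the compression of $D\pi_L$ to the tangent space of~$\partial K$.
It is symmetric and $0\leq P\leq I$, so
$\dive_\top Z=\operatorname{tr}(I-P)\geq1-\det P$.
Moreover, $\det P$ does not exceed the Jacobian
of the bijection $\pi_L:\partial K\to\partial L$. Hence
\[
  |\partial K|-|\partial L|\leq n\int_{\partial K}\dist(x,L)\,.
\]
By approximation, this holds for $L=(1-\varepsilon)K$.
The quotient $\dist(x,(1-\varepsilon)K)/\varepsilon$ is bounded by~$|x|$
and tends to $x\cdot\nu$ at regular points of~$\partial K$ as $\varepsilon\to0$.
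We conclude that
\[
  |\partial K|\leq\int_{\partial K}x\cdot\nu=d\,|K|=|\partial B_1|\,.
\]
This contradicts the isoperimetric inequality.

\medskip\noindent
\fbox{The limit is a ball.}
We adapt Fuglede's expansion~\cite{Fuglede} to the inner parallel sets.
Below, $C$ and~$c$ are positive constants depending only on~$d$.
Place the origin at a maximum point of $x_0\mapsto\int_\Omega|x-x_0|^{2-d}\,\der x$.
These points tend to the centre of~$K$. Put $\xi(x):=|x|+\rho(x)-1$.
For $0\leq t\leq\frac12$, we can write
\[
  \partial\Omega_t=\big\{(1-t+\xi_t(\theta))\,\theta:\ \theta\in\Sph^n\big\}\,,
\]
where $\xi_t$ represents the restriction of~$\xi$ to $\partial\Omega_t$.
By convexity, $\xi_t\to0$ in $W^{1,\infty}(\Sph^n)$, uniformly in~$t$.
Decompose $\xi_t=a_t+\ell_t+w_t$ into spherical harmonics
of degree $0$, $1$ and at least~$2$.
The volume constraint gives $a_0\leq0$, and the choice of the origin gives $\ell_0=0$.

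Let $\beta$ be the angle between $x$ and~$\nu$. Define
\[
  N(t):=\int_{\partial\Omega_t}|x-(x\cdot\nu)\nu|^2\,,
  \qquad\mbox{so that}\qquad
  c\,\|\nabla\xi_t\|^2\leq N(t)\leq C\,\|\nabla\xi_t\|^2\,,
\]
where $\|\cdot\|$ is the norm of $L^2(\Sph^n)$.
The function~$N$ is non-increasing.
Indeed, for $t'<t$, the map $x\mapsto x+(t-t')\nu$
sends the regular points of $\partial\Omega_t$ into $\partial\Omega_{t'}$.
It preserves the integrand, and its inverse is a nearest-point projection,
hence $1$-Lipschitz.
Furthermore, $\partial_t\xi_t=1-1/\cos\beta\leq0$ almost everywhere. It follows that
\begin{equation}\label{drift}
  a_t\leq0\,,\qquad
  \|\ell_t\|\leq C\int_0^tN\,,\qquad
  \|\ell_t\|^2\leq o(1)\int_0^tN\,.
\end{equation}

Let $\chi$ be equal to~$1$ on $[0,\frac14]$, to~$0$ on $[\frac12,\infty)$,
and affine in between. We apply Lemma~\ref{Lem.weight} with
\[
  s:=\tfrac12\,,\qquad \omega:=e^{\gamma\chi(\rho)\xi}\,,\qquad Z:=\omega\,x/|x|\,,
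\]
where $\gamma\geq1$ is a constant to be chosen. On~$U$ we have, for large~$k$,
\[
  \dive_\top Z=\omega\left(\gamma\chi\sin^2\beta+\frac{n-\sin^2\beta}{|x|}\right),
  \qquad
  |\nabla\omega|^2\leq C\gamma^2\omega^2(\xi^2+\sin^2\beta)\,.
\]
For fixed~$\gamma$, both $\gamma^2/k$ and $\gamma^2\|\xi_t\|_{W^{1,\infty}}$
are eventually less than one.
Taylor expansion in polar coordinates then gives
\[
  J(t)\leq(1-t)^{n-2}\int_{\Sph^n}
  \Big(n\xi_t+\gamma\chi(t)\big(n\xi_t^2-|\nabla\xi_t|^2\big)\Big)
  +C\big(\|\xi_t\|^2+\|\nabla\xi_t\|^2\big)\,,
\]
with $C$ independent of~$\gamma$.
Since $a_t\leq0$ and $a_t\to0$,
the term linear in~$a_t$ absorbs all the terms in~$a_t^2$.
We also have $\|\nabla\ell_t\|^2=n\|\ell_t\|^2$ and $\|\nabla w_t\|^2\geq2d\,\|w_t\|^2$.
Therefore
\[
  J(t)\leq\big(C-c\,\gamma\chi(t)\big)\|\nabla w_t\|^2+C\|\ell_t\|^2\,.
\]
Fix $\gamma$ so large that $C-c\gamma\leq-1$. Using~\eqref{drift}, we obtain
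\begin{equation}\label{levels}
  J(t)\leq-cN(t)+o(1)\int_0^tN\quad\mbox{for}\quad t\leq\tfrac14\,,
  \qquad
  J(t)\leq CN(\tfrac14)\quad\mbox{for}\quad\tfrac14\leq t\leq\tfrac12\,.
\end{equation}

It remains to bound~$E$.
Write $|\partial\Omega_{1/2}|=|\partial B_1|(\frac12+\mu)^n$.
Expanding the perimeter, and absorbing $a_{1/2}^2$ as before,
we get $\mu\leq CN(\frac12)\leq CN(\frac14)$. By~\eqref{BM},
\[
  |\partial\Omega_{1-r}|\leq|\partial\Omega_{1/2}|\big((2r)^n+C\mu_+\big)
  \qquad\mbox{for}\quad0<r<\tfrac12\,.
\]
On $\Omega_{1/2}$ we have $\omega=1$, and \eqref{radial.d} gives
$\int_0^{1/2}(\phi'^2+k^2\phi^2)(2r)^n\,\der r=b(\frac12)$.
The coarea formula thus yields $E\leq Ck^2\phi(\frac12)^2N(\frac14)$.

Finally, put $\mathcal N:=\int_0^{1/4}b(1-t)N(t)\,\der t$.
This number is positive, because otherwise all the sets~$\Omega_t$
with $0<t<\frac14$, and hence~$\Omega$, would be balls.
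The monotonicity of $b$ and~$N$ gives
\[
  \int_0^{1/4}b(1-t)\left(\int_0^tN\right)\der t\leq\mathcal N\,,
  \qquad
  \mathcal N\geq\tfrac18\,b(\tfrac78)\,N(\tfrac14)\,.
\]
By~\eqref{asymptotics}, we have $b(\frac34)+k^2\phi(\frac12)^2=o\big(b(\frac78)\big)$.
So Lemma~\ref{Lem.weight} and~\eqref{levels} give
\[
  Q[f]\leq\big(-c+o(1)\big)\,\mathcal N<0
\]
for large~$k$. This last contradiction proves Theorem~\ref{Thm.strong}.
\qed

\begin{thebibliography}{99}

\bibitem{AFK}
P.~R.~S. Antunes, P.~Freitas and D.~Krej\v{c}i\v{r}\'{\i}k,
\emph{Bounds and extremal domains for Robin eigenvalues with negative boundary parameter},
Adv. Calc. Var. \textbf{10} (2017), 357--379.

\bibitem{Bareket}
M.~Bareket,
\emph{On an isoperimetric inequality for the first eigenvalue of a boundary value problem},
SIAM J. Math. Anal. \textbf{8} (1977), 280--287.

\bibitem{Bossel}
M.-H. Bossel,
\emph{Membranes \'elastiquement li\'ees: extension du th\'eor\`eme de
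Rayleigh--Faber--Krahn et de l'in\'egalit\'e de Cheeger},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{302} (1986), 47--50.

\bibitem{BFNT}
D.~Bucur, V.~Ferone, C.~Nitsch and C.~Trombetti,
\emph{A sharp estimate for the first Robin--Laplacian eigenvalue
with negative boundary parameter},
Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. \textbf{30} (2019), 665--676.

\bibitem{DSZ}
G.~Dai, Y.~Sun and Y.~Zhang,
\emph{The sharp planar threshold in Bareket's conjecture},
arXiv:2612.09325 (2026).

\bibitem{Daners}
D.~Daners,
\emph{A Faber--Krahn inequality for Robin problems in any space dimension},
Math. Ann. \textbf{335} (2006), 767--785.

\bibitem{FNT}
V.~Ferone, C.~Nitsch and C.~Trombetti,
\emph{On a conjectured reverse Faber--Krahn inequality
for a Steklov-type Laplacian eigenvalue},
Commun. Pure Appl. Anal. \textbf{14} (2015), 63--82.

\bibitem{FK}
P.~Freitas and D.~Krej\v{c}i\v{r}\'{\i}k,
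\emph{The first Robin eigenvalue with negative boundary parameter},
Adv. Math. \textbf{280} (2015), 322--339.

\bibitem{Fuglede}
B.~Fuglede,
\emph{Stability in the isoperimetric problem for convex or nearly spherical
domains in $\Real^n$},
Trans. Amer. Math. Soc. \textbf{314} (1989), 619--638.

\bibitem{GKP}
N.~Gavitone, D.~Krej\v{c}i\v{r}\'{\i}k and G.~Paoli,
\emph{A reverse Faber--Krahn inequality for the Robin Laplacian
with negative boundary parameter: small coupling in all dimensions},
arXiv:2606.24341 (2026).

\bibitem{PP}
K.~Pankrashkin and N.~Popoff,
\emph{Mean curvature bounds and eigenvalues of Robin Laplacians},
Calc. Var. Partial Differential Equations \textbf{54} (2015), 1947--1961.

\bibitem{PW}
L.~E. Payne and H.~F. Weinberger,
\emph{Some isoperimetric inequalities for membrane frequencies and torsional rigidity},
J. Math. Anal. Appl. \textbf{2} (1961), 210--216.

\bibitem{Schneider}
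R.~Schneider,
\emph{Convex bodies: the Brunn--Minkowski theory},
second edition, Cambridge University Press, 2014.

\bibitem{Zhao}
L.~Zhao,
\emph{An isoperimetric inequality for the first Robin eigenvalue
with a negative boundary parameter},
arXiv:2612.01460 (2026).

\end{thebibliography}

\end{document}
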